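\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Wrap}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oH}{\overline{\mathcal{H}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Perf}{\mathrm{Perf}\,}
\newcommand{\Coh}{\mathrm{Coh}}
\DeclareMathOperator*{\colim}{colim}

\title[Mirror symmetry for toric complete intersections]{Homological mirror symmetry for complete intersections in toric varieties, via Floer theory}
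\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the derived category of coherent sheaves on a tropically smooth complete intersection in a smooth quasi-projective toric variety is equivalent to the split-closed Fukaya category of its mirror Landau-Ginzburg model. The A-model counts holomorphic discs in a toric Calabi-Yau manifold which is in general not exact. Its objects are arbitrary monomially admissible, tautologically unobstructed Lagrangian branes. This extends work of Abouzaid and Auroux, who obtained a fully faithful embedding when the ambient variety is a torus. The main step is a generation theorem, proved by stretching the diagonal in the fiber and by a grading argument in the base.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Abouzaid, Auroux and Katzarkov \cite{AAK} associate to a complete intersection in a toric variety, near a tropical limit, a mirror Landau-Ginzburg model. It is a toric Calabi-Yau manifold $Y$ whose superpotential is a sum of monomials. Homological mirror symmetry predicts that its Fukaya category is equivalent to the derived category of the complete intersection.

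When the ambient variety is a torus, Abouzaid and Auroux constructed this Fukaya category and proved that it contains the derived category \cite[Theorem 1.2, Corollary 1.4, Theorem 6.7]{AA}. They left open whether the embedding is an equivalence \cite[Remarks 1.5 and 6.13]{AA}, and they outlined, at the level of cohomology, an extension to toric compactifications \cite[\S1.4]{AA}. We prove the equivalence for such compactifications, complete or partial, in every codimension.

Let $\K$ be the Novikov field in the variable $t$ over an arbitrary field, and let $U\subset\K^*$ be the group of elements of valuation zero. Given lattice polytopes $P_1,\dots,P_k\subset\R^n$, with sets of lattice points $P_{i,\Z}$, consider
\begin{equation}\label{eq:f}
f_i=\sum_{\alpha\in P_{i,\Z}}a_{i,\alpha}\,t^{\nu_i(\alpha)}x^\alpha,\qquad a_{i,\alpha}\in U,\quad 1\le i\le k,
\end{equation}
and the polyhedron
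\[
\Delta_Y=\{(\xi,\eta)\in\R^n\oplus\R^k \mid \mu_{i,\alpha}:=\eta_i-\langle\alpha,\xi\rangle+\nu_i(\alpha)\ge0\ \text{ for all } i,\alpha\}.
\]
We assume \emph{tropical smoothness}: each inequality defines a facet, and at every point of $\Delta_Y$ the vectors $(-\alpha,e_i)$ for which $\mu_{i,\alpha}=0$ are part of a basis of $\Z^{n+k}$. Then $\Delta_Y$ is the moment polyhedron of a toric manifold $Y$ with $c_1(Y)=0$, whose toric divisors we denote by $Z_{i,\alpha}$. For $k=1$ this is the hypothesis of \cite{AA}.

Let $\Sigma$ be a smooth projective fan in $\R^n$ on whose cones the functions $\xi\mapsto\max_{\alpha\in P_i}\langle\alpha,\xi\rangle$ are linear. Let $\V$ be its set of primitive ray generators, and $\overline V$ the toric variety over $\K$ with outer normal fan $\Sigma$. We identify toric divisors on $\overline V$ with elements of $\Z^\V$. Thus $H^0(\cO(D))$ is spanned by the monomials $x^p$ with $p$ in
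\[
P(D)=\{p\in\R^n\mid\langle p,v\rangle\le D_v\ \text{ for all } v\in\V\}.
\]
Each $f_i$ is a section of $\cO(h_i)$, where $h_{i,v}=\max_{\alpha\in P_i}\langle\alpha,v\rangle$. Let $\oH\subset\overline V$ be their common zero locus. Finally, choose a reduced toric divisor $D_\infty$, possibly zero, and put
\[
V=\overline V\setminus D_\infty,\qquad \cH=\oH\cap V.
\]
By equivariant compactification and resolution, every smooth quasi-projective toric variety on whose cones the above functions are linear arises as such a $V$.

\subsection{Monomially admissible Fukaya categories}

The superpotential is a sum of the monomials with exponents
\[
\bm_i=(0,e_i)\quad(1\le i\le k),\qquad \bm_v=(v,h_{1,v},\dots,h_{k,v})\quad(v\in\V),
\]
where the $v$ belonging to $D_\infty$ are omitted. A Lagrangian submanifold is admissible if the argument of each monomial is locally constant where that monomial is large, and avoids a fixed value, called the stop. Our branes are graded and spin, carry unitary local systems, and bound no holomorphic discs for an almost complex structure which is part of their data. They need not be exact or fibered.

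In Section \ref{s:fukaya} we associate a Fukaya category $\F$ to any countable collection of such branes. We obtain the partially wrapped category $\Wrap$ from $\F$ by removing the stops that correspond to $D_\infty$. Both categories are twisted by a bulk class
\[
\bb=\prod b_{i,\alpha}^{[Z_{i,\alpha}]}\in H^2(Y;U),\qquad b_{i,\alpha}\in U,
\]
which is the exponential of the class used in \cite{AA}. If $D_\infty=0$ then $\Wrap=\F$. If $V$ is the torus, then $\Wrap$ is the fiberwise wrapped category, in the formulation by monomial admissibility suggested in \cite[Remark 6.6]{AA}.

\subsection{The main theorem}

For each $D\in\Z^\V$ there is a brane $L_D$, obtained by parallel transport of a Lagrangian section of $(\mathbb C^*)^n\to\R^n$ over a product of $k$ U-shaped arcs. We write $\Perf$ for the idempotent completion of the category of twisted complexes.

\begin{theorem}\label{thm:main}
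There is a bulk class $\bb$ such that, for every countable collection of admissible branes containing the $L_D$, there is an equivalence
\[
\Perf\Wrap\ \simeq\ D^b\Coh(\cH)
\]
which takes $L_D$ to $\cO_\cH(D)$. More precisely, for every choice of the $b_{i,\alpha}$ such an equivalence holds for a complete intersection of the form \eqref{eq:f}, and the resulting map $(b_{i,\alpha})\mapsto(a_{i,\alpha})$ is a bijection.
\end{theorem}

\begin{corollary}
If $V$ is the torus, then $L_0$ split-generates $\Wrap$, and
\[
H\Wrap^*(L_0,L_0)\simeq\K[x_1^{\pm1},\dots,x_n^{\pm1}]/(f_1,\dots,f_k).
\]
If $V$ is projective, then $\F$ is smooth and proper, and $\Perf\F\simeq D^b\Coh(\oH)$.
\end{corollary}

No condition is imposed on the canonical class of $V$ or of $\cH$. For example, tropically smooth complete intersections of every multidegree exist in $\mathbb P^n$: their Cayley polytopes are Nakajima polytopes, which have regular unimodular triangulations \cite{DHZ}.

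\begin{remark}
We control curves at infinity with almost complex structures adapted to cylindrical coordinates. The K\"ahler metric of \cite[\S4]{AA} is tailored to the normal fan of the Newton polytope, and we do not use it. We do not construct a comparison functor between these two implementations.

We also do not treat Lagrangians which need bounding cochains, nor degenerations for which $Y$ is an orbifold. Both would call for virtual techniques.
\end{remark}

\subsection{The generation argument}

The branes $L_D$ split-generate a copy of $D^b\Coh(\oH)$ inside $\Perf\F$. Since $\oH$ is smooth and projective, it is enough to show that a twisted complex $X$ orthogonal to all the $L_D$ is zero. We argue by induction on $k$.

For $k=0$ we have $Y=T^*T^n$. We deform the diagonal by a large multiple of a Morse function on $T^n$, chosen so that no intersection point escapes to infinity. Up to terms of arbitrarily high valuation, the Floer complex of any brane with $X$ then becomes a sum of tensor products of Floer complexes with cotangent fibers. These are acyclic, and acyclicity is an open condition over $\K$.

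For $k\ge1$, the induction hypothesis shows that $X$ is orthogonal to every U-shaped brane. Rotating the ends of a brane $K$ once around the base therefore does not change $HF^*(K,X)$. On the other hand, $m$ rotations move all generators into degrees of absolute value $2m+O(1)$. Hence $HF^*(K,X)=0$.

\subsection{Related works}

The closest earlier work is \cite{AA}. From it we take the localization framework, the cup functor, the use of the Leibniz rule to find the Floer differential, and the matching of bulk parameters. Nadler \cite{Nadler2} treats the pair of pants by microlocal sheaves. For compact hypersurfaces, Cannizzo \cite{Cannizzo} and Azam, Cannizzo, Lee and Liu \cite{ACLL} prove cohomology-level embeddings for theta divisors. For $k=0$, the computation with sections is due to Abouzaid \cite{Ab} and Hanlon \cite{Hanlon}, and Hanlon and Hicks \cite{HH} prove generation in the exact partially wrapped category. The opposite direction of mirror symmetry, for subvarieties of tori, is the subject of \cite{GS,MSZ}.

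Decomposing the diagonal of a cotangent bundle into products of fibers goes back to Nadler \cite{Nadler1}; see \cite{AI} for generation of closed non-exact Lagrangians by a cotangent fiber. Our rotation lemma is a cohomological form of the wrapping triangle of \cite{GPS2}, proved by projection arguments as in \cite{BC}. The use of a rotation to shift gradings is due to Seidel \cite{SeGraded}. Reading the disc potential from a Floer differential is the idea behind \cite{CHL}.

\subsection*{Plan of the paper}
Section \ref{s:model} introduces coordinates at infinity on $Y$, and Section \ref{s:fukaya} defines the categories. Section \ref{s:calc} computes the Floer cohomology of the $L_D$. Section \ref{s:detect} proves the two vanishing criteria, and Section \ref{s:proof} deduces Theorem \ref{thm:main}.

We use the standard transversality, gluing and orientation theory for tautologically unobstructed Lagrangians, as in \cite{SeBook} and \cite[\S3]{AA}. We supply the compactness estimates that are specific to our setting.

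\section{The mirror Landau-Ginzburg model}\label{s:model}

\subsection{The complete intersection}

\begin{lemma}\label{l:smooth}
For all $a_{i,\alpha}\in U$, the sections $f_1,\dots,f_k$ vanish transversely. In particular $\oH$ is smooth and projective (possibly empty or disconnected), and the Koszul complex resolves $\cO_{\oH}$.
\end{lemma}

\begin{proof}
Consider a point of $\oH$, over a valued extension of $\K$, in the orbit associated to a cone $\tau$. Lift it to a point $x$ of the open torus. On this orbit, $f_i$ restricts, up to a monomial, to the sum of the terms lying on the face of $P_i$ selected by $\tau$. Let $S_i$ be the set of exponents of those terms which have least valuation at $x$.

Take $\xi=-\mathrm{val}(x)+Cw$, with $w$ in the relative interior of $\tau$ and $C\gg0$. Over $\xi$ there is a point of $\Delta_Y$ where all the $\mu_{i,\alpha}$ with $\alpha\in S_i$ vanish. The corresponding vectors $(-\alpha,e_i)$ are therefore independent over the residue field.

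Let $c_{i,\alpha}\ne0$ be the residues of these terms, after normalizing their valuation to zero. Then $\sum_{\alpha\in S_i}c_{i,\alpha}=0$. The rows of the normalized logarithmic Jacobian along the orbit reduce to the vectors $\sum_{\alpha\in S_i}c_{i,\alpha}\alpha$. These are independent, because $(-\sum c_{i,\alpha}\alpha,0)=\sum c_{i,\alpha}(-\alpha,e_i)$.
\end{proof}

\subsection{Coordinates at infinity}

All angles take values in $\R/\Z$. On the open orbit $Y^\circ$, let $y\in T^n$ and $\theta_1,\dots,\theta_k$ be the angles conjugate to $\xi$ and $\eta$. Then $\omega=d\lambda$, where $\lambda=\langle\xi,dy\rangle+\sum\eta_i\,d\theta_i$. The Hamiltonian flow $\phi_G^s$ of a function $G(\xi,\eta)$ translates the angles by $s\nabla G$. The monomial with exponent $\bm_i$ has argument $\theta_i$, and the one with exponent $\bm_v$ has argument
\[
\theta_v=\langle y,v\rangle+\sum_i h_{i,v}\theta_i .
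\]

Expand each $\xi\in\R^n$ in a cone of $\Sigma$ containing it, as $\xi=\sum_v\xi_v\,v$. The coefficients $\xi_v\ge0$ are piecewise linear functions of $\xi$. Let $\rho_v$ be the convolution of $\xi_v$ with a fixed non-negative bump function of integral one, supported in the unit ball. For $\sigma\in\R^\V$ put $\rho_\sigma=\sum\sigma_v\rho_v$. This function is convex when $\sigma$ is nef. For a large constant $R_0$, set
\[
r_v=\rho_v(\xi)-R_0,\qquad r_i=\eta_i-\rho_{h_i}(\xi)-R_0 .
\]
From now on the indices $a,a'$ range over $\V\sqcup\{1,\dots,k\}$.

\begin{lemma}\label{l:coords}
The function $\max_a r_a$ is proper and bounded below. If $R_0$ is large, then on $\{r_a>0\}$ the function $\theta_a$ is smooth, and the derivative of $r_{a'}$ in the direction $\bm_a$ is $1$ for $a'=a$ and $0$ otherwise.
\end{lemma}

\begin{proof}
Both $\rho_v-\xi_v$ and $\rho_{h_i}-\max_\alpha(\langle\alpha,\xi\rangle-\nu_i(\alpha))$ are bounded. This gives the first assertion, and shows that $\{r_i>0\}$ misses the divisors $Z_{i,\alpha}$.

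The monomial with exponent $\bm_v$ vanishes on $Z_{i,\alpha}$ only if $h_{i,v}-\langle\alpha,v\rangle\ge1$. In that case
\[
\xi_v\le\sum_w\xi_w\,(h_{i,w}-\langle\alpha,w\rangle)=\max_{\alpha'\in P_i}\langle\alpha',\xi\rangle-\langle\alpha,\xi\rangle,
\]
and the right-hand side is bounded on $Z_{i,\alpha}$. So $\theta_v$ is smooth on $\{r_v>0\}$.

The statement about derivatives is clear for $a=i$. If $r_v>0$, the unit ball around $\xi$ lies in the open star of $v$. There, translation by $v$ increases $\xi_v$ at unit speed and preserves the other $\xi_w$. This computes the derivatives of the $r_w$, and that of $r_i$ is $h_{i,v}-h_{i,v}=0$.
\end{proof}

It follows that
\[
\pi_a=(r_a,\theta_a)\colon\{r_a>0\}\to(0,\infty)\times\R/\Z
\]
is a symplectic fibration with flat connection. Its horizontal planes are spanned by the Hamiltonian vector field of $r_a$ and by the translation $\partial_a$ of the moment coordinates in the direction $\bm_a$. Parallel transport for $\pi_a$ preserves all the other $\pi_{a'}$.

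Let $Y'$ be the model associated to $f_1,\dots,f_{k-1}$ and the same fan. Forgetting $\eta_k$ identifies the fibers of $\pi_k$ over $\{\theta_k=0\}$ with $Y'$. Parallel transport then gives
\begin{equation}\label{eq:monodromy}
\{r_k>0\}\cong\bigl((0,\infty)\times\R\times Y'\bigr)\big/\ (r,\theta,z)\sim(r,\theta+1,\phi^1_{\rho_{h_k}}z).
\end{equation}
Here the symplectic form is the product form, and the other $\pi_a$ are pulled back from $Y'$. The same description applies to each $\pi_i$. For $k=0$ we denote the model by $F=\R^n\times T^n$.

\section{The Fukaya category of the Landau-Ginzburg model}\label{s:fukaya}

\subsection{Admissible branes}

A tame almost complex structure $J$ is \emph{admissible} if there is an $R$ such that, for each $a$, on $\{r_a\ge R\}$ it is invariant under $\partial_a$ and makes $\pi_a$ holomorphic. Here $r+\sqrt{-1}\,\theta$ is the complex coordinate on the cylinder.

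The horizontal planes of the different $\pi_a$ are mutually symplectically orthogonal, so these conditions are compatible and leave a contractible set of choices at each point. One constructs admissible structures by patching over a compact set and extending by translation. They can be chosen compatible with $\omega$ and invariant under the torus action.

\begin{definition}
A \emph{brane} is a properly embedded Lagrangian $K\subset Y$, equipped with a grading, a spin structure, a $\bb$-twisted unitary local system of finite rank, and a compatible admissible $J_K$, such that:
\begin{enumerate}
\item for some $R$ and all $a$, the function $\theta_a$ is locally constant on $K\cap\{r_a\ge R\}$ and takes finitely many values there, called the \emph{$a$-phases} of $K$;
\item no non-constant $J_K$-holomorphic disc has boundary on $K$, and no non-constant $J_K$-holomorphic sphere meets $K$.
\end{enumerate}
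The brane is \emph{admissible} if none of its phases is $0$. An \emph{isotopy} is a smooth family of branes, with a common $R$, whose underlying Lagrangian isotopy is exact.
\end{definition}

By (1), $K$ is invariant under $\partial_a$ on $\{r_a\ge R\}$, where it fibers over finitely many rays. For $a=k$, its fibers over these rays are branes in $Y'$, which we call its \emph{ends}. Compactly supported Hamiltonian flows and the flows of the $r_a$ act on branes, by pushing forward $J_K$.

We will repeatedly use the following consequence of the argument principle. Let $u$ be a holomorphic polygon, disc or sphere. Its \emph{multiplicity} at a point of the cylinder, away from the projection of its boundary, is the degree of $\pi_a\circ u$ over that point.
\begin{itemize}
\item[(M)] The multiplicity is locally constant and vanishes on unbounded components. It jumps across an arc by the net number of times the boundary of $u$ runs along that arc. Over a region where $\pi_a$ is holomorphic, it is non-negative and vanishes only at points missed by $u$. Over such a region $\pi_a\circ u$ is open at interior points, unless it is constant on the whole domain.
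\end{itemize}
This remains true if the complex structure of the cylinder depends on the point of the domain. In particular, if all boundary conditions are radial over $\{r_a\ge R\}$, where $\pi_a$ is holomorphic, and a corner lies in $\{r_a<R\}$, then $r_a\circ u\le R$.

Ends can be \emph{bent}. Take an isotopy of $\{r\ge R\}$ which is the identity near $r=R$, and which only reparametrizes $\theta$ for large $r$. Lift it horizontally and apply it to $K$. Transport the vertical part of $J_K$, keeping the horizontal part standard. By (M), a disc or sphere for the new structure lies in $\{r_a\le R\}$ or in a fiber of $\pi_a$. In either case it comes from one for $J_K$, so bending is an isotopy of branes.

\subsection{The directed category}\label{ss:directed}

Choose disjoint closed intervals $I_a<I'_a$ in $(0,1)$. We take their midpoints generic and their lengths small, so that $I_v$ and $I'_v$ have disjoint neighborhoods $N_v$ and $N'_v$ with the following property:
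\begin{equation}\label{eq:generic}
\text{for each } y\in T^n,\ \ \{v\in\V\mid\langle y,v\rangle\in N_v\cup N'_v\}\ \text{ is linearly independent.}
\end{equation}
Inside $I_a$ choose disjoint intervals $I_{a,0}<I_{a,1}<I_{a,2}<\cdots$.

Let $\bL$ be a countable collection of admissible branes. For $K\in\bL$ and $j\ge1$, choose a representative $K^j$ of \emph{level} $j$. This is a brane isotopic to $K$ through admissible branes, with $a$-phases in $I_{a,j}$. By bending, we arrange that $K^{j+1}$ is obtained from $K^j$ by an isotopy along which the phases do not decrease. We put representatives of different levels in general position.

The directed category $\cD$ has objects $K^j$. Its morphisms from $K^j$ to $N^{j'}$ are $CF^*(K^j,N^{j'})$ if $j>j'$, multiples of the identity if the two objects are equal, and zero otherwise. The operations count polygons for consistent domain-dependent admissible structures, equal to $J_K$ along a boundary component labelled by $K$. A polygon is weighted by $t^{\mathrm{area}}$, by $\bb$, and by holonomy.

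By (M) and Lemma \ref{l:coords}, the polygons with given boundary conditions lie in a compact set. There is no bubbling at the boundary. Since $c_1(Y)=0$, for generic data there are no sphere bubbles in moduli spaces of dimension at most one \cite[Remark 3.18]{AA}.

An isotopy from $K_0$ to $K_1$ along which phases do not decrease defines a \emph{continuation element} in $HF^0(K_1,K_0)$, provided the phases of $K_0$ and $K_1$ are disjoint. It counts discs with one output and a moving boundary condition, as in \cite[\S3.4]{AA}. These discs are confined by the Hopf lemma: at a large boundary maximum of $r_a\circ u$, the angle $\theta_a\circ u$ would increase along the boundary, whereas the isotopy is traversed backwards. On a compact set, the topological energy bounds the geometric energy up to a constant. Continuation elements compose, and multiplication by them induces the continuation maps.

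We define $\F$ to be the localization of $\cD$ at the continuation elements $K^{j+1}\to K^j$. As usual, it is independent of the auxiliary choices up to quasi-equivalence, so we are free to make convenient ones.

\subsection{Invariance and localization}\label{ss:invariance}

Every twisted complex over $\F$ is isomorphic to the image of a twisted complex $X$ over $\cD$. We may assume that the differential of $X$ involves no identity morphisms. Write $X_l$ for the branes which occur in $X$.

Let $K$ be any brane whose phases are disjoint from those of $X$. After a compactly supported perturbation of $K$, we have a finite-dimensional complex $CF^*(K,X)$. Its differential counts strips with one boundary on $K$, and with inputs from the differential of $X$ along the other boundary.

\begin{lemma}\label{l:invariance}
The cohomology $HF^*(K,X)$ is invariant under isotopies of $K$ during which its phases remain disjoint from those of $X$. The same holds with the two arguments exchanged.
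\end{lemma}

\begin{proof}
We need to confine the continuation strips, for isotopies in either direction. Use coordinates $(s,\tau)\in\R\times[0,1]$, with the moving brane along $\tau=0$, and fix $a$ and a large $R$.

Each ray of $X$ is flanked by unbounded sectors which the boundary of $u$ does not meet. By (M), $r_a\circ u\le R$ along $\tau=1$.

Where $r_a\circ u>R$ this function is harmonic. Along $\tau=0$ we have $\partial_\tau(r_a\circ u)=-\partial_s(\theta_a\circ u)$, whose absolute value is less than a constant $C$ determined by the isotopy. So $r_a\circ u+C\tau$ has no maximum along $\tau=0$ in this region, and therefore $r_a\circ u\le R+C$.

The same bound applies to the homotopies which show that the two continuation maps are mutually inverse.
\end{proof}

Thus $\colim_jHF^*(K^j,-)$ stabilizes and inverts the continuation elements $N^{j'+1}\to N^{j'}$. The standard computation of a localization (\cite[\S3.5]{AA}, \cite[\S3]{GPS1}) gives
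\begin{equation}\label{eq:hom}
H\F^*(K,X)=HF^*(K^j,X)\qquad\text{whenever $j$ exceeds the levels in $X$.}
\end{equation}
Hence $\F$ is proper, and enlarging $\bL$ induces a fully faithful functor. We will enlarge $\bL$ whenever convenient.

Let $\Phi$ be the time one flow of $\rho_{D_\infty}$. It preserves all phases, so it acts on $H\F$ once we close $\bL$ under $\Phi$. The flow, followed by a push to the next level, gives continuation elements $w_K\colon\Phi K\to K$. We define $\Wrap$ to be the localization of $\F$ at the $w_K$.

For a morphism $\psi\colon N\to K$ we have, up to powers of $t$,
\[
w_K\circ\Phi(\psi)=\psi\circ w_N,\qquad w_{\Phi K}=\Phi(w_K).
\]
The first identity compares moving $N$ forward with moving $K$ backward. As in \cite[Lemma 3.19]{AA}, one interpolates by sharing the motion between the two boundaries. Both motions remain monotone, so the Hopf lemma confines the curves throughout. These identities show that $\colim_mH\F^*(\Phi^mN,-)$ inverts every $w_K$. Consequently
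\begin{equation}\label{eq:wrapped}
H\Wrap^*(N,K)=\colim_m H\F^*(\Phi^mN,K).
\end{equation}

\subsection{The cup functor}

In the strip $\{(r,\theta)\in(0,\infty)\times\R\}$, fix a family of U-shaped arcs $\gamma_s\subset\{r\ge\frac12\}$, $s\ge0$, through the point $*=(1,0)$. The ends of $\gamma_s$ are the rays $\theta=\theta_s^--1$ and $\theta=\theta_s^+$. Here $\theta_s^+<\theta_s^-$ increase with $s$, and lie in $I_{k,j}$ for $s=j$.

We choose the family to be swept out by a non-negative Hamiltonian which vanishes only at $*$, so that any two arcs meet only at $*$, transversely. For integers $j>j'$ we also require that $\gamma_j$ meets the translate $\gamma_{j'}+1$ (by $1$ in $\theta$) transversely in a single point $c$, and that there are no triple points other than $*$.

In the cylinder, $\gamma_j$ and $\gamma_{j'}$ then meet at $*$ and $c$. They enclose a single bounded region, the \emph{inner region}, which contains the points with small $r$. With the convention of \cite[\S5.2]{AA}, $*$ has degree $0$ and $c$ has degree $-1$. The strips from $c$ to $*$ have multiplicity one on the inner region.

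Call $J$ \emph{fibered} if $\pi_k$ is holomorphic on $\{r_k\ge\frac14\}$. For a brane $N\subset Y'$, use \eqref{eq:monodromy} to define $\cup N$, with representatives
\[
(\cup N)^j=\gamma_j\times N^j .
\]
Equip these with fibered structures equal to $J_{N^j}$ over the arc. They are branes by (M). For tuples of such objects we use fibered Floer data, which restrict over $*$ to the data chosen in $Y'$.

Regular data exist in this class. Letting the complex structure of the cylinder vary with the domain, over a compact set, makes the non-constant projections regular. Perturbing the components of $J$ with values in $\ker d\pi_k$ takes care of the vertical directions. A constant projection occurs at $*$, or at $c$ for a strip. It contributes a rank one Cauchy-Riemann operator of index zero, which is invertible \cite[Lemma 11.5]{SeBook}. Such a polygon is therefore regular if it is regular in its fiber. For iterated cups we impose these conditions for all the $\pi_i$ simultaneously.

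\begin{proposition}\label{prop:cup}
The inclusion of the generators lying over $*$ is a strict $A_\infty$-functor of directed categories. It preserves continuation elements, and so induces a functor $\cup\colon\F(Y')\to\F(Y)$.
\end{proposition}

\begin{proof}
Consider a polygon all of whose inputs lie over $*$. An output over $c$ would force multiplicity $-1$ on the inner region. So the output lies over $*$, all multiplicities vanish, and the projection is constant. The polygon is thus one of those counted in $Y'$.

For a disc with moving boundary condition $\gamma_s\times N_s$, the same reasoning shows that the output lies over $*$ and that the projection stays in $\{r\ge\frac14\}$. By Stokes' theorem, the area of the projection is minus the boundary integral of the non-negative Hamiltonian which moves the arcs. The projection is therefore constant, and the disc is a continuation disc in $Y'$.
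\end{proof}

\section{Computation of Floer cohomology}\label{s:calc}

The Lagrangians whose Floer complexes we compute in this section lie in $Y^\circ$ and are exact for $\lambda$. We rescale all generators by their actions. By Stokes' theorem, the weight of a polygon $u$ then becomes, apart from holonomy,
\begin{equation}\label{eq:weight}
\prod_{i,\alpha}\bigl(b_{i,\alpha}\,t^{\nu_i(\alpha)}\bigr)^{u\cdot Z_{i,\alpha}}.
\end{equation}

\subsection{Lagrangian sections of the fiber}

For $\sigma\in\R^\V$, let $\ell(\sigma)=\{y=\nabla\rho_\sigma(\xi)\}\subset F$. Its $v$-phase is $\sigma_v$ modulo $1$. We regard $y\in\R^n$ as the element $(\langle y,v\rangle)_v$ of $\R^\V$, so that $\ell(y)$ is a cotangent fiber of $T^n$. Let $\mathfrak t_x$ be the torus $\{\xi=0\}$, with the local system of holonomy $x^{-1}$, where $x\in U^n$.

\begin{lemma}\label{l:sections}
Suppose that $\sigma-\sigma'$ is ample and generic. Then $CF^*(\ell(\sigma),\ell(\sigma'))$ lies in degree zero and has a basis $\vartheta_p$ indexed by $p\in P(\sigma-\sigma')\cap\Z^n$. When both successive differences are ample, $\vartheta_p\cdot\vartheta_q=\vartheta_{p+q}$. The generators $e'$ of $CF^*(\ell(\sigma'),\mathfrak t_x)$ and $e$ of $CF^*(\ell(\sigma),\mathfrak t_x)$ satisfy $e'\cdot\vartheta_p=x^pe$.
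\end{lemma}

\begin{proof}
These are \cite[Propositions 5.6, 5.7, 5.9]{AA}; we recall why the proofs apply here. The gradient of the convex function $\rho_{\sigma-\sigma'}$ takes values in $P(\sigma-\sigma')$ and attains every interior point. By genericity and Sard's theorem, each lattice point $p$ of this polytope is an interior regular value. So $\rho_{\sigma-\sigma'}-\langle p,\cdot\rangle$ has a unique critical point, which is a non-degenerate minimum.

Lifting to the universal cover determines the output of a triangle and its holonomy. To count triangles, translate the convex functions (or the torus) in $\xi$ until the three corners coincide. The phases of the lifts do not change, so the count is unchanged by Lemma \ref{l:invariance}. In the final position only the constant triangle remains, and it counts $+1$.
\end{proof}

For $D\in\Z^\V$, let $\ell_D$ be the object with representatives $\ell_D^j=\ell(\epsilon-D)$, where the $\epsilon_v\in I_{v,j}$ are generic. Let $L_D=\cup\cdots\cup\ell_D$ be its $k$-fold cup.

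For $S\subset\{1,\dots,k\}$ write $h_S=\sum_{i\in S}h_i$. Call $E\in\Z^\V$ \emph{very positive} if $E-h_S+\epsilon$ is ample for all $S$ and all $\epsilon\in[-1,1]^\V$. If $D'-D$ is very positive and $j>j'$, Lemma \ref{l:sections} identifies $CF^*(\ell_D^j,\ell_{D'}^{j'})$ with $H^0(\overline V,\cO(D'-D))$, compatibly with products.

\subsection{Discs with boundary on a torus}

In this subsection $k=1$, and we drop the index $i$. Let $\kappa\subset\{r\ge\frac12\}$ be an embedded loop going once around the cylinder. Parallel transport of $\{\xi=0\}$ over $\kappa$ gives a Lagrangian torus $T$.

A class in $H_2(Y,T)$ is determined by its intersection numbers $m=(m_\alpha)$ with the $Z_\alpha$. Its boundary is $\sum m_\alpha(-\alpha,1)$, and its Maslov index is $2\sum m_\alpha$. Moreover $\sum m_\alpha$ is the multiplicity of the region below $\kappa$.

By (M), non-constant discs for a fibered $J$ have positive Maslov index. Hence, for $\sum m_\alpha=1$, the signed count $n_m$ of discs of class $m$ through a generic point of $T$ is well defined. It is invariant under deformations of $(T,J)$ during which non-constant discs have positive Maslov index. Put
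\begin{equation}\label{eq:g}
g(x)=\sum_{m}n_m\prod_\alpha\bigl(b_\alpha t^{\nu(\alpha)}x^\alpha\bigr)^{m_\alpha}.
\end{equation}

\begin{lemma}\label{l:potential}
We have $g=\sum_{\alpha\in P_\Z}a_\alpha(b)\,t^{\nu(\alpha)}x^\alpha$, and $b\mapsto a(b)$ is a bijection from $U^{P_\Z}$ to itself.
\end{lemma}

\begin{proof}
Deform $\kappa$ to a round circle, so that $T$ is a toric fiber, and deform $J$ to a torus-invariant fibered structure. For any torus-invariant $J$ the divisors $Z_\alpha$ are holomorphic, being fixed loci of circle subgroups. A disc on any toric fiber then has all $m_\alpha\ge0$, and area $\sum m_\alpha\mu_\alpha$. So non-constant discs have positive Maslov index, and we may vary the fiber and the invariant structure freely.

For such a $J$, a stable disc of Maslov index two consists of a disc in a basic class $\beta_\alpha$ (meeting only $Z_\alpha$, once) together with spheres. By Gromov compactness, $n_m\ne0$ implies $m=\beta_\alpha+\beta$, where $\beta$ is zero or a spherical class of positive area. Only finitely many such classes occur below any given area.

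To find $n_{\beta_\alpha}$, move the fiber close to the interior of the facet $\mu_\alpha=0$, and take $J$ standard nearby. By monotonicity, discs of the small area $\mu_\alpha$ stay in the local model $\mathbb C\times(\mathbb C^*)^n$. There, exactly one such disc passes through each point of $T$, and it is regular (compare \cite{CO}). Thus $n_{\beta_\alpha}=\pm1$.

A spherical class $\beta$ with intersection numbers $m_\alpha$ satisfies $\sum m_\alpha\alpha=0$ and $\sum m_\alpha\nu(\alpha)=\omega(\beta)$. Therefore
\[
a_\alpha(b)=\pm b_\alpha\Bigl(1+\sum_{\omega(\beta)>0}\pm\, n_{\beta_\alpha+\beta}\;b^\beta\,t^{\omega(\beta)}\Bigr),
\]
where the areas that occur are bounded below by a positive constant. The equations $a_\alpha(b)=a_\alpha$ can now be solved uniquely by successive approximation, as in \cite[Proposition 5.33]{AA}.
\end{proof}

For general $k$, let $g_i$ be the polynomial \eqref{eq:g} for the model $Y_i$ associated to $P_i$ and $\nu_i$ alone, with bulk parameters $(b_{i,\alpha})_\alpha$. From now on $\bb$ is arbitrary, and $\oH$ and $\cH$ are defined by $g_1,\dots,g_k$. Lemma \ref{l:smooth} applies to them, and by Lemma \ref{l:potential} a unique choice of the $b_{i,\alpha}$ gives $g_i=f_i$.

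\subsection{The Floer differential}

\begin{proposition}\label{prop:koszul}
Let $D'-D$ be very positive and $j>j'$. Then $CF^*(L_D^j,L_{D'}^{j'})$ is isomorphic to the Koszul complex of $g_1,\dots,g_k$ on
\[
\bigoplus_{S\subset\{1,\dots,k\}}H^0\bigl(\overline V,\cO(D'-D-h_S)\bigr)[\,|S|\,].
\]
Hence $HF^*(L_D^j,L_{D'}^{j'})=H^*(\oH,\cO(D'-D))$ lies in degree zero. The iterated cup functor induces the restriction map from $H^0(\overline V,\cO(D'-D))$, which is surjective, and Floer products correspond to products of sections.
\end{proposition}

\begin{proof}
Write $L,L'$ for the two branes. Their intersections lie over the $2^k$ points whose $i$-th coordinate is $c$ for $i\in S$, and $*$ for $i\notin S$. By \eqref{eq:monodromy}, at such a point the slope of the second section is increased by $h_S$. Lemma \ref{l:sections} gives the stated summand $C_S$, in degree $-|S|$.

\smallskip\noindent\emph{The case $k=1$.} Write $\zeta_p$ for the generators over $c$, and $\vartheta_q$ for those over $*$. Let $L''=\gamma_0\times\mathfrak t_x$. We regard its local system as the restriction of the one on $Y^\circ$ with holonomy $x^{-1}$ in the $y$ directions and trivial holonomy in the $\theta$ direction. We trivialize this local system over the contractible Lagrangians $L$ and $L'$, using their given lifts to the universal cover.

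The complex $CF^*(L,L'')$ has generators $e_*$ and $e_c$, in degrees $0$ and $-1$. Similarly $CF^*(L',L'')$ has generators $e'_*$ and $e'_c$. We claim that
\begin{equation}\label{eq:three}
e'_*\cdot\vartheta_q=x^qe_*,\qquad e'_*\cdot\zeta_p=\pm x^pe_c,\qquad \partial e_c=\pm g(x)\,e_*,
\end{equation}
with signs independent of $p$ and $x$.

The first identity follows from Proposition \ref{prop:cup} and Lemma \ref{l:sections}.

The triangles counted by the second have multiplicity zero near $r=\frac14$. They therefore lift to the product of the strip with $F$, with boundary over $\gamma_j$, $\gamma_{j'}+1$ and $\gamma_0+1$. The Floer complexes of these lifts are each concentrated in one degree, so the count is independent of $J$, and we may take $J$ to be a product. The count is then that of the unique triangle bounded by the three arcs, times the fiber count of Lemma \ref{l:sections}.

For the third identity, let $c$ now denote the intersection of $\gamma_j$ with $\gamma_0+1$. Choose the loop $\kappa$ to follow $\gamma_0+1$ from $c$ to $*+1$, and to run from $*$ to $c$ above $\gamma_j$. The curves $\kappa$ and $\gamma_j$ meet only at $*$ and $c$, and they bound the inner region and one lune. Consider strips of index one between $L$ and the torus $T$.
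\begin{itemize}
\item Those from $e_*$ to $e_c$ cover the lune only. For a product structure there is exactly one, and it is constant in the fiber direction.
\item Those from $e_c$ to $e_*$ have multiplicity one on the inner region and zero on the lune. Their boundary on $T$ lies in $T\cap L''$. Choosing the same Floer data over the inner region, they are exactly the strips counted by $\partial e_c$.
\end{itemize}
By Oh's formula \cite{Oh}, the square of the differential on $CF(L,T)$ counts the discs of Maslov index two on $T$, class by class. So the number of strips from $e_c$ to $e_*$ with intersection numbers $m$ is $n_m$, up to an overall sign. Their weight is \eqref{eq:weight} times the holonomy $\prod x^{m_\alpha\alpha}$. This proves \eqref{eq:three}.

Write $\partial\zeta_p=\sum s_{p,q}\vartheta_q$. Since $\partial e'_*=0$ for degree reasons, the Leibniz rule for $e'_*\cdot\zeta_p$ gives
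\[
\sum_qs_{p,q}\,x^q=\pm x^pg(x)\qquad\text{for all }x\in U^n.
\]
As $U$ is infinite, $\partial$ is multiplication by $\pm g$.

\smallskip\noindent\emph{The general case.} By (M), no strip goes from $*$ to $c$ in any factor, and a strip whose two ends agree in the $i$-th factor has constant $i$-th projection. So the differential has components only from $C_S$ to $C_{S\setminus\{i\}}$. The strips contributing to such a component lie in a fiber of $(\pi_{i'})_{i'\ne i}$.

This fiber is a copy of $Y_i$, in which $L$ and $L'$ restrict to cups of sections. By the case $k=1$, the component is multiplication by $\pm g_i$. The relation $\partial^2=0$ forces the signs to anticommute around each square. After changing the signs of the $C_S$ with $S\neq\emptyset$, we obtain the Koszul complex.

The line bundles $\cO(D'-D-h_S)$ are ample, so they have no higher cohomology on the toric variety $\overline V$. By Lemma \ref{l:smooth}, the complex computes $H^*(\oH,\cO(D'-D))$. It lives in non-positive degrees, so its cohomology is concentrated in degree zero and is a quotient of $C_\emptyset$. The assertion about products follows from Proposition \ref{prop:cup}.
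\end{proof}

\section{Vanishing criteria for twisted complexes}\label{s:detect}

\subsection{Stretching the diagonal}

\begin{proposition}\label{prop:fiber}
Let $k=0$, let $X$ be a twisted complex over $\cD$, and let $E\in\Z^\V$. Suppose that $HF^*(\ell(E+y),X)=0$ for all $y\in[0,1]^n$ such that $\langle y,v\rangle\notin I_v+\Z$ for every $v$. Then $X$ is zero in $\Perf\F$.
\end{proposition}

\begin{proof}
Applying $\phi^{-1}_{\rho_E}$, which preserves phases, we may assume $E=0$. By \eqref{eq:hom} and Lemma \ref{l:invariance}, it suffices to prove $HF^*(K,X)=0$ for every brane $K$ whose $v$-phases lie in $I'_v$ for all $v$.

\smallskip\noindent\emph{Step 1: a Morse function.} Choose functions $\beta_v$ on $\R/\Z$, supported in $N_v\cup N'_v$, with derivative $-1$ on $I_v$ and $+1$ on $I'_v$. Let $\beta$ be a generic $C^1$-small Morse perturbation of $\sum_v\beta_v(\langle y,v\rangle)$. Call $y\in T^n$ \emph{free} if $\langle y,v\rangle\notin I_v\cup I'_v$ for all $v$.

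Suppose that $\langle y,w\rangle\in I_w\cup I'_w$. By \eqref{eq:generic}, there is a covector $m$ with $\langle m,w\rangle=1$ which kills every other $v$ such that $\langle y,v\rangle\in N_v\cup N'_v$. It can be taken from a finite set independent of $y$. Then
\begin{equation}\label{eq:dbeta}
\langle m,d\beta\rangle\le-\tfrac12\ \text{ if }\langle y,w\rangle\in I_w,\qquad
\langle m,d\beta\rangle\ge\tfrac12\ \text{ if }\langle y,w\rangle\in I'_w .
\end{equation}
In particular the critical points of $\beta$ are free. By genericity, the cotangent fibers over them are transverse to $K$ and to the $X_l$.

\smallskip\noindent\emph{Step 2: intersections stay bounded.} In $F^-\times F$, with coordinates $(\xi,y;\xi',y')$, consider
\[
\Gamma_s=\{y=y',\ \xi'-\xi=s\,d\beta(y)\},\qquad
\Gamma_\infty=\bigsqcup_{y\in\mathrm{crit}\,\beta}\ell(y)\times\ell(y).
\]
There is a constant $C$ with the following property. At a point of $K$, we have $\xi_v\le C$ unless $\langle y,v\rangle\in I'_v$. At a point of $X_l$, we have $\xi'_v\le C$ unless $\langle y',v\rangle\in I_v$.

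Take a point of $\Gamma_s\cap(K\times X_l)$, and suppose $\langle y,w\rangle\in I_w$. With $m$ as above, $\langle m,\xi\rangle$ is bounded, and $\langle m,\xi'\rangle=\xi'_w+O(1)$ is bounded below. For large $s$ this contradicts \eqref{eq:dbeta}. The case $\langle y,w\rangle\in I'_w$ is symmetric.

So for large $s$, every intersection point has $y$ free. It therefore lies in a fixed box $B_{\varrho_0}$, where $B_\varrho=\{|\xi|,|\xi'|\le\varrho\}$.

\smallskip\noindent\emph{Step 3: a model for $HF^*(K,X)$.} Let $\Gamma$ be the image of the diagonal under a compactly supported Hamiltonian isotopy of $F^-\times F$. Define a complex $C(\Gamma)$, generated by the points of $\Gamma\cap(K\times X_l)$. Its differential counts strips with one boundary on $\Gamma$ and the other on $K\times X$, with inputs from the differential of $X$ in the second factor. These are quilted strips in the sense of \cite{WW}. We use almost complex structures which are products of admissible ones near the second boundary and outside a compact set, and which extend the data chosen for $X$.

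Unfolding such a strip gives a map to $F$, which is discontinuous along the seam only at points mapping to a fixed compact set. So (M) confines these strips. There is no bubbling on $\Gamma$, which is exact. Hence the cohomology of $C(\Gamma)$ does not depend on $\Gamma$. Taking $\Gamma$ to be the diagonal shows that it is $HF^*(K,X)$.

For $\Gamma_\infty$, use regular product data whose first factor is invariant under translation of the strip and independent of the marked points. In a rigid solution one of the two factors is constant. So
\[
C(\Gamma_\infty)=\bigoplus_{y\in\mathrm{crit}\,\beta}CF(K,\ell(y))\otimes CF(\ell(y),X)
\]
up to shifts, and this complex is acyclic by hypothesis. Denote its differential by $\partial_\infty$.

\smallskip\noindent\emph{Step 4: comparison.} Fix $\varrho>\varrho_0$. We construct a Lagrangian $\Gamma$ as in Step 3 which coincides with $\Gamma_\infty$ in $B_\varrho$, and which meets $K\times X$ only in $B_{\varrho_0}$.

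As $s\to\infty$, $\Gamma_s$ converges smoothly to $\Gamma_\infty$ on $B_{\varrho+1}$. Take $s$ large. The Lagrangian $\Gamma_s$ is the graph of the flow of $\mp s\beta$. Cut off this Hamiltonian by a function of $\xi/\varrho'$, with $\varrho'\gg s+\varrho$. Where the cutoff has an effect, $|\xi|$ is of order $\varrho'$, and the flow moves $\xi$ by $O(s)$ and $y$ by $O(s/\varrho')$. Since $I_v$ and $I'_v$ are disjoint, this creates no intersections.

Next, the components of $\Gamma_\infty$ are contractible. So a small Hamiltonian isotopy supported in $B_{\varrho+1}$ makes the graph coincide with $\Gamma_\infty$ in $B_\varrho$. The angles remain free in $B_{\varrho+1}$, so no intersections appear outside $B_{\varrho_0}$. This gives the required $\Gamma$.

The complexes $C(\Gamma)$ and $C(\Gamma_\infty)$ have the same generators. With the same product data, they also have the same strips inside $B_\varrho$. Our branes and almost complex structures are translation invariant at infinity. Thus the structures are uniformly tame for the flat metric, and the union of $\Gamma_\infty$ and the $K\times X_l$ is uniformly modelled on clean intersections of linear Lagrangians. By the monotonicity lemma \cite{Sikorav}, a strip of either kind which leaves $B_\varrho$ has area at least $c_0(\varrho-\varrho_0)$, where $c_0>0$ is independent of $\varrho$ and $s$.

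The strips of smaller area are already regular. We achieve regularity for the others by a perturbation small enough to preserve the counts below area $c_0(\varrho-\varrho_0)-1$. The differential of $X$ has finitely many coefficients, and boundedly many of them enter each term. Hence, for a constant $C'$ independent of $\varrho$, the matrices of the two differentials satisfy
\[
\partial\equiv\partial_\infty\pmod{t^{\,c_0\varrho-C'}} .
\]
Since $\partial_\infty$ is acyclic, it has a non-zero minor of size half the dimension of the complex. For large $\varrho$, the same minor of $\partial$ is non-zero. So $C(\Gamma)$ is acyclic, and $HF^*(K,X)=0$.
\end{proof}

\subsection{Rotating the ends}

Now let $k\ge1$, and write $\phi^s$ for the flow of $r_k$. We transport gradings along this flow.

\begin{lemma}\label{l:rotate}
Let $X$ be a twisted complex such that $H\F^*(\cup N,X)=0$ for every admissible brane $N\subset Y'$. Let $K$ be a representative whose level $j$ exceeds the levels in $X$. Then $HF^*(\phi^mK,X)\cong HF^*(K,X)$ as graded vector spaces, for all integers $m\ge0$.
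\end{lemma}

\begin{proof}
If $X$ has no $k$-phases, this follows from Lemma \ref{l:invariance}. Otherwise, let $I\subset(0,1)$ be the smallest interval containing them. Consider any brane $K$ whose $k$-phases avoid $I$, and whose other phases lie in the $I_{a,j}$. Lift its $k$-phases to
\[
\max I<\varphi_1<\dots<\varphi_p<\min I+1 .
\]
Choose $R$ so large that all intersections among $K$ and the $X_l$ lie in $\{r_k<R\}$, and that beyond $R$ these branes are radial and $\pi_k$ is holomorphic for all the Floer data.

Form $K'$ by bending the last ray, inside $\{r>R\}$, forward across $I$ to a phase between $\max I+1$ and $\varphi_1+1$. We let the bent arc cross each ray of $X$ once. We first show that
\begin{equation}\label{eq:onecross}
HF^*(K',X)\cong HF^*(K,X).
\end{equation}

Let $Q$ be a thin neighborhood of the part of the bent arc which crosses $I$. We achieve transversality by perturbations over $Q$ and over $\{r\le R\}$. The generators of $CF^*(K',X)$ are the \emph{old} ones, coming from $CF^*(K,X)$, and \emph{new} ones lying over $Q$.

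Let $\Omega$ be the bounded region of $\{r>R\}$ which lies below the bent arc, between the angle $\varphi_p$ and the first ray of $X$. The region on the other side of this part of the arc is unbounded. So the multiplicity of a polygon on $\Omega$ is the net number of times its boundary on $K'$ runs along this part of the arc.

For polygons between an old and a new generator, this number is $+1$ in one direction and $-1$ in the other. By (M), only one direction occurs. Hence either the old or the new generators span a subcomplex, and the others span the quotient.

For polygons between two old or two new generators, the multiplicity on $\Omega$ is zero. By (M), their boundary on $K'$ then avoids the part of the arc adjacent to $\Omega$. There are two cases.
\begin{itemize}
\item If both generators are old, this boundary does not reach $Q$. All multiplicities in $\{r>R\}$ vanish, and the polygon lies in $\{r_k\le R\}$. These are the polygons of $CF^*(K,X)$.
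\item If both are new, this boundary stays over $Q$. The polygon lies over the union of $\{r\le R\}$, $Q$, and the closed sector of angles $I$ below $Q$.
\end{itemize}
Let $K^\cup$ be the brane which agrees with $K'$ over $Q$, and continues by parallel transport along two rays just before and just after $I$. By (M), the polygons of $CF^*(K^\cup,X)$ lie over the same union. Choosing the same Floer data there, we identify the complex of new generators with $CF^*(K^\cup,X)$.

Now $K^\cup$ is isotopic to a representative of $\cup N$, up to a shift, where $N$ is a parallel transport of the end of $K$ that was bent. Indeed, move its first ray backward through the angle $0$, and deform the arc to $\gamma_j$. No phase meets those of $X$ during this isotopy. By Lemma \ref{l:invariance}, \eqref{eq:hom} and the hypothesis, $CF^*(K^\cup,X)$ is acyclic. This proves \eqref{eq:onecross}.

Apply \eqref{eq:onecross} to the $p$ rays in turn, at successively larger radii. Let $\widehat K_s$ denote the brane obtained from $K$ by bending all rays together through the angle $s$. The outcome of our $p$ steps is isotopic to $\widehat K_1$, by bendings whose phases avoid $I$. The isotopy $\phi^s(\widehat K_{1-s})$ has constant phases and joins $\widehat K_1$ to $\phi^1K$. This proves the case $m=1$, and the lemma follows by iteration.
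\end{proof}

\begin{lemma}\label{l:degree}
Let $K$ be a brane whose phases are disjoint from those of $X$. There is a constant $C$ such that, for all integers $m\ge0$, the group $HF^d(\phi^mK,X)$ vanishes unless $|d|\ge2m-C$.
\end{lemma}

\begin{proof}
The map $\phi^m$ preserves all the $r_a$ and all phases. So the intersections of $\phi^mK$ with the $X_l$ lie in a compact set $\{\max r_a\le R\}$, which is independent of $m$ and invariant under the flow.

We compute gradings with a toric K\"ahler structure and the toric holomorphic volume form $\Theta$, which has weight $(0,1,\dots,1)$. Near a point $z$, the map $\phi^s$ acts by the element $s\nabla r_k$ of the torus, where $\nabla r_k$ depends only on the moment coordinates. Hence $d\phi^s_z$ is the composite of a linear map of the form $\mathrm{id}+sM$ with the differential of a fixed rotation. This rotation multiplies $\Theta$ by $e^{2\pi\sqrt{-1}s}$.

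For a basis $u_1,\dots,u_{n+k}$ of $T_zK$, we therefore have
\[
\Theta(d\phi^su_1,\dots,d\phi^su_{n+k})=e^{2\pi\sqrt{-1}s}\,q(s),
\]
where $q$ is a polynomial of degree at most $n+k$. It has no real root, since $d\phi^s(T_zK)$ is Lagrangian. So its argument varies by at most $(n+k)\pi$ along the real line.

The grading function is $1/\pi$ times a lift of the argument of $\Theta$. That of $\phi^mK$ thus differs from that of $K$ by $2m$, with an error of at most $n+k$. The grading functions of $K$ and of the $X_l$ are bounded on our compact set. Finally, the degree of an intersection point is within $n+k$ of the difference of the two grading functions, and these estimates survive a small perturbation.
\end{proof}

Fixing a degree and letting $m\to\infty$, we deduce from Lemmas \ref{l:rotate} and \ref{l:degree} and from \eqref{eq:hom}:

\begin{proposition}\label{prop:base}
Let $k\ge1$. If a twisted complex $X$ satisfies $H\F^*(\cup N,X)=0$ for every admissible brane $N\subset Y'$, then $X$ is zero in $\Perf\F$.\qed
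\end{proposition}

\section{Proof of the main theorem}\label{s:proof}

\subsection{The mirror functor}

Fix a very positive divisor $A$, and let $\mathcal A\subset\Perf\F$ be the thick subcategory generated by the $L_D$.

\begin{lemma}\label{l:resolve}
For all $D$ and $m_0$, the object $L_D$ lies in the thick subcategory generated by the $L_{D-mA}$ with $m\ge m_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:cup} it suffices to treat $k=0$. The monomials at the vertices of $P(A)$, say $N$ in number, have no common zero on $\overline V$. By Lemma \ref{l:sections}, their Koszul complex defines a twisted complex $X$ over $\cD$, with terms
\[
\textstyle\bigwedge^q\K^N\otimes\ell^{\,q+1}_{D-qA}[q],\qquad0\le q\le N.
\]
Here the higher products vanish for degree reasons.

Take $E$ sufficiently ample and $y$ generic as in Proposition \ref{prop:fiber}. The integer $\lfloor\langle y,v\rangle-\epsilon\rfloor$ is independent of $\epsilon\in I_v$, and bounded; call it $E'_v$. By Lemma \ref{l:sections}, $CF^*(\ell(E+y),X)$ is the complex of global sections of the same Koszul complex, twisted by $\cO(D+E+E')$. This complex of sheaves is exact and its terms are sums of ample line bundles, so its complex of sections is exact.

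By Lemma \ref{l:invariance}, the same vanishing holds for non-generic $y$. Proposition \ref{prop:fiber} gives $X\simeq0$. Hence $\ell_D$ is generated by the $\ell_{D-qA}$ with $q\ge1$, and the lemma follows by iteration.
\end{proof}

\begin{proposition}\label{prop:functor}
There is an $A_\infty$-functor $\Psi\colon\Perf\F\to D(\mathrm{QCoh}\,\oH)$ which takes $L_D$ to $\cO_{\oH}(D)$ and restricts to an equivalence $\mathcal A\simeq D^b\Coh(\oH)$.
\end{proposition}

\begin{proof}
Consider the full subcategory of $\cD$ on the objects $G_m=L^m_{-mA}$, $m\ge1$. By Proposition \ref{prop:koszul}, its cohomology lies in degree zero, so it is formal. Its modules are complexes of graded modules, in positive degrees, over the ring
\[
\K\oplus\bigoplus_{m>0}H^0(\oH,\cO(mA)),
\]
whose Proj is $\oH$. Define $\Psi(K)$ to be the sheafification of the module $\bigoplus_m\F(G_m,K)$.

By Proposition \ref{prop:koszul}, for large $m$ the cohomology of $\F(G_m,L_D)$ is $H^0(\oH,\cO(D+mA))$, with its usual module structure. So $\Psi(L_D)\cong\cO_{\oH}(D)$. If $D'-D$ is very positive, the same proposition shows that $\Psi$ takes $\vartheta_p$ to $x^p$, and hence induces an isomorphism
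\[
H\F^*(L_D,L_{D'})\to\mathrm{Ext}^*(\cO_{\oH}(D),\cO_{\oH}(D')).
\]

For fixed $D'$, the objects $M$ such that $\Psi$ is an isomorphism on $H\F^*(M,L_{D'})$ form a thick subcategory. By Lemma \ref{l:resolve}, it contains every $L_D$. So $\Psi$ is fully faithful on $\mathcal A$. Its image is thick and contains all powers of an ample line bundle, which split-generate $D^b\Coh(\oH)$ because $\oH$ is smooth and projective.
\end{proof}

\subsection{Generation}

\begin{theorem}\label{thm:generation}
We have $\mathcal A=\Perf\F$. Hence $\Psi$ is an equivalence $\Perf\F\simeq D^b\Coh(\oH)$.
\end{theorem}

\begin{proof}
We argue by induction on $k$, for all collections of branes and all bulk classes at once. Let $K$ be an object of $\F$. Since $\F$ is proper, $H\F^0(-,K)$ is a cohomological functor of finite type on $\mathcal A\simeq D^b\Coh(\oH)$. On the derived category of a smooth projective variety, every such functor is representable \cite[Theorem 1.1]{BVdB}.

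We obtain an object $K_{\mathcal A}\in\mathcal A$ and a morphism $K_{\mathcal A}\to K$ whose cone $M$ satisfies $H\F^*(L_D,M)=0$ for all $D$. The object $M\oplus M[1]$ is isomorphic to a twisted complex $X$ over $\cD$. It remains to show that $X\simeq0$.

Suppose $k=0$. A cotangent fiber $\ell(y)$ whose phases avoid the $I_v$ is isotopic to some $\ell_D^j$ with $j$ large, through sections whose phases avoid those of $X$. So $HF^*(\ell(y),X)=0$ by Lemma \ref{l:invariance} and \eqref{eq:hom}. Proposition \ref{prop:fiber} now applies.

Suppose $k\ge1$, and let $N$ be any admissible brane in $Y'$. Adjoin $N$ and $\cup N$ to our collections. By induction, $N$ is split-generated by the $(k-1)$-fold cups of the $\ell_D$. By Proposition \ref{prop:cup}, $\cup N$ lies in $\mathcal A$. Hence $H\F^*(\cup N,X)=0$, and Proposition \ref{prop:base} applies.
\end{proof}

\subsection{Removing stops}

The flow $\Phi$ takes $L_D$ to $L_{D-D_\infty}$. Let $s_\infty$ be the canonical section of $\cO(D_\infty)$.

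\begin{lemma}\label{l:continuation}
The functor $\Psi$ takes $w_{L_D}$ to a non-zero constant multiple of $s_\infty$.
\end{lemma}

\begin{proof}
First let $k=0$. Composition with $w_{\ell_D}$ is the continuation map
\[
HF^*(G_m,\ell_{D-D_\infty})\to HF^*(G_m,\ell_D).
\]
It can be computed on the universal cover, so it preserves the index $p$ of the generators. Take $m$ large and let $\vartheta_p$ be a generator of the source. Throughout the isotopy, $p$ stays in the interior of the relevant polytope, so the phases of the two corresponding lifts remain distinct. By Lemma \ref{l:invariance}, applied on the cover, $\vartheta_p$ maps to a non-zero multiple of $\vartheta_p$. The section $\Psi(w_{\ell_D})$ of $\cO(D_\infty)$ is therefore a non-zero multiple of $x^0=s_\infty$.

For general $k$, Proposition \ref{prop:cup} shows that $w_{L_D}$ is the iterated cup of $w_{\ell_D}$. By Proposition \ref{prop:koszul}, its image under $\Psi$ is the restriction of this section to $\oH$.
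\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The category $\Perf\Wrap$ is the idempotent completion of the quotient of $\Perf\F$ by the thick subcategory $\mathcal N$ generated by the cones of the $w_K$. We claim that $\Psi(\mathcal N)$ consists of the complexes supported on $D_\infty\cap\oH$.

By Lemma \ref{l:continuation}, $\Psi(\mathcal N)$ contains the cones of $s_\infty\colon\cO(D-D_\infty)\to\cO(D)$. A complex $M$ supported on $D_\infty$ is annihilated by some power $s_\infty^m$. It is then a summand of $M\otimes\mathrm{Cone}(s_\infty^m)$, which lies in $\Psi(\mathcal N)$ because the $\cO(D)$ split-generate.

Conversely, by Theorem \ref{thm:generation} and Lemma \ref{l:continuation},
\[
\colim_mH\F^*(\Phi^mL_D,K)=H^*\bigl(\cH,\Psi(K)\otimes\cO(-D)\bigr).
\]
We saw in Section \ref{ss:invariance} that the left-hand side inverts every $w_K$. Since this holds for all $D$, the morphism $\Psi(w_K)$ restricts to an isomorphism on $\cH$. This proves the claim.

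The quotient of $D^b\Coh(\oH)$ by the complexes supported on $D_\infty$ is $D^b\Coh(\cH)$, which is idempotent complete. So $\Psi$ induces an equivalence $\Perf\Wrap\simeq D^b\Coh(\cH)$ taking $L_D$ to $\cO_\cH(D)$, where $\cH$ is defined by $g_1,\dots,g_k$. By Lemma \ref{l:potential}, the coefficients of the $g_i$ depend bijectively on the $b_{i,\alpha}$, and in particular we can arrange that $g_i=f_i$ for all $i$.
\end{proof}

\end{document}
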